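# Time-periodic choreographies of solitons in the 3D Schrödinger–Poisson equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct exact solutions of the gravitational Schrödinger–Poisson (Hartree) equation on large flat three-tori in which several solitons orbit one another forever. Every symmetric nondegenerate choreography of the $N$-body problem is realized, in all sufficiently large boxes and for most frequencies. In particular, we obtain binaries moving on slowly precessing Kepler ellipses, with eccentricity as close as desired to any value in $(0,1)$. This settles, in a periodic box, the elliptic case of the two-soliton problem, whose hyperbolic and parabolic cases were solved in $\mathbb R^3$ by Krieger, Martel and Raphaël. The obstruction is a small-divisor problem caused by resonances between the orbital motion and the radiation field. We show that resonant radiation exerts no force on the solitons at leading order. The small eigenvalues of the linearized operator are therefore monotone in the frequency, and a Nash–Moser scheme converges.

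**Contents.** 1. Introduction. 2. The ground state. 3. Point-mass dynamics. 4. Modulation and approximate solution. 5. Linearization. 6. Invertibility of the linearized operator. 7. Main result: construction of the solutions.

## 1. Introduction

A cloud of bosons held together by its own gravity can form a soliton, known as a boson star since the work of Ruffini and Bonazzola [21]. Two distant solitons attract each other like point masses, so one expects solutions that reproduce the orbits of celestial mechanics. For unbounded orbits the interaction fades with time, and such solutions were constructed by Krieger, Martel and Raphaël [17]. They left open the case of bound orbits. There the solitons are accelerated forever, and the harmonics of their motion resonate with the surrounding waves.

We solve this problem in a periodic box, the setting of cosmological simulations of wave dark matter [23]. Let $\Lambda\subset\mathbb R^3$ be a lattice and $\mathbb M=\mathbb R^3/\Lambda$. Let $G$ be the zero-mean solution of $\Delta G=4\pi(\delta_0-|\mathbb M|^{-1})$. Near the origin,
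$$G(x)=-|x|^{-1}+H(x),$$
with $H$ smooth and even. On the box $\mathbb M_L=\mathbb R^3/L\Lambda$ we consider
$$i\partial_t\psi=-\tfrac12\Delta\psi+(G_L*|\psi|^2)\psi,\qquad G_L(y)=L^{-1}G(y/L).\tag{1.1}$$
The soliton of unit mass in $\mathbb R^3$ is $e^{i\mu t}Q$, where $\mu>0$ and $Q$ is the positive radial ground state:
$$-\tfrac12\Delta Q+\mu Q+\Phi Q=0,\qquad \Phi=-|\cdot|^{-1}*Q^2,\qquad \|Q\|_{L^2}=1.\tag{1.2}$$

### 1.1. Main contribution

We first describe the limiting model. Fix $N\ge2$ and let $\mathbb T=\mathbb R/2\pi\mathbb Z$. For any function of $\varphi\in\mathbb T$, write $f_j(\varphi)=f(\varphi+2\pi j/N)$. A *choreography* of frequency $\omega>0$ is a loop $q:\mathbb T\to\mathbb R^3$ such that $q_0(\varphi),\dots,q_{N-1}(\varphi)$ are always distinct in $\mathbb M$ and
$$\ddot q+\sum_{j=1}^{N-1}\nabla G(q-q_j)=0.\tag{1.3}$$
Here a dot stands for $\omega\partial_\varphi$. Thus $N$ unit masses chase each other along one curve. The linearization of (1.3) is
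$$\mathcal J\xi=\ddot\xi+\sum_{j=1}^{N-1}\nabla^2G(q-q_j)(\xi-\xi_j).$$

Let $\mathcal G$ be a finite group of maps $(\varphi,x)\mapsto(\sigma\varphi+c,Ax)$, where $\sigma=\pm1$, $A\in O(3)$ and $A\Lambda=\Lambda$. We assume that some element of $\mathcal G$ has $\sigma=-1$. A loop is *symmetric* if $\xi(\sigma\varphi+c)=A\xi(\varphi)$ for all elements of $\mathcal G$. A symmetric choreography is *nondegenerate* if no nonzero symmetric loop solves $\mathcal J\xi=0$. By the implicit function theorem, it then belongs to a smooth family parametrized by $\omega$.

**Theorem 1.1.** *Let $q(\cdot;\omega)$ be a smooth family of symmetric nondegenerate choreographies, with $\omega$ in a compact interval $I\subset(0,\infty)$, and let $s>0$. There are $L_0,C>0$ such that for every $L\ge L_0$ there is a compact set $\mathcal C_L\subset I$ with*
$$|I\setminus\mathcal C_L|\le L^{-s}$$
*and the following property. For every $\omega\in\mathcal C_L$, equation (1.1) has a smooth global solution*
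$$\psi(t,y)=e^{iEt}\,u(L^{-3/2}\omega t,y),\qquad |E-\mu|\le CL^{-1},$$
*where $u$ is $2\pi/N$-periodic in its first variable and, for some real function $\theta$ on $\mathbb T$,*
$$\sup_{\varphi\in\mathbb T}\Big\|u(\varphi,\cdot)-\sum_{j=0}^{N-1}e^{i\theta_j(\varphi)}Q\big(\cdot-Lq_j(\varphi;\omega)\big)\Big\|_{H^1(\mathbb M_L)}\le CL^{-1/2}.\tag{1.4}$$

In (1.4) the radial function $Q$ is evaluated at the distance in $\mathbb M_L$. Section 3 verifies the hypothesis for eccentric binaries, which gives the following unconditional statement.

**Corollary 1.1.** *Let $\Lambda=\mathbb Z^3$, $e_*\in(0,1)$ and $\delta>0$. There is a family as in Theorem 1.1, with $N=2$, along which the bodies stay at distance less than $\delta$, the osculating eccentricity stays within $\delta$ of $e_*$, and the osculating semi-major axis varies by a factor less than $1+\delta$. Hence every sufficiently large cubic box carries exact two-soliton solutions that follow such a precessing Kepler ellipse for all time.*

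**Remark 1.1 (Fixed torus).** The function $L^2\psi(L^2t,Lx)$ solves the equation on $\mathbb M$ itself. So the theorem also concerns one fixed equation, and gives solitons of mass close to $L$ and width $1/L$ for every large $L$.

**Remark 1.2 (Orbits in free space).** A symmetric nondegenerate choreography of the Newtonian problem in $\mathbb R^3$, shrunk by a small factor, persists on every torus whose lattice is preserved by $\mathcal G$. This follows from the implicit function theorem, and Theorem 1.1 then applies.

**Remark 1.3 (Scope).** The box is essential to the proof, because it returns the emitted radiation. We make no claim about bound orbits in $\mathbb R^3$, about unequal masses, or about stability.

### 1.2. Previous results on interacting solitons

The ground state was shown to be unique by Lieb [19] and nondegenerate by Lenzmann [18]. Newton's law for solitons on finite time intervals goes back to Bronski–Jerrard [6] and, for Hartree equations, to Fröhlich–Tsai–Yau [11]. Longer intervals were reached in [9, 10, 15]. For a soliton in a weak external potential, Bambusi and Maspero [1] control the mechanical energy up to any polynomial time.

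The closest work is that of Krieger, Martel and Raphaël [17], who built two-soliton solutions along hyperbolic and parabolic Kepler orbits. Their construction integrates from $t=+\infty$ and needs the solitons to separate. For the Vlasov–Poisson system, Campos, del Pino and Dolbeault [7] found bound configurations that rotate rigidly, which is a stationary problem in the rotating frame. To our knowledge, Theorem 1.1 gives the first exact solutions of (1.1) that follow a bound, non-rigid $N$-body orbit.

Time-periodic solutions of Hamiltonian PDEs with small divisors were constructed by Craig–Wayne [8] and, in higher dimension, by Bourgain [4, 5]. We use Bourgain's separation of resonant Fourier modes, in the form proved for all flat tori by Berti and Maspero [3].

We also borrow three methods. Excluding parameters by the variation of eigenvalues is used by Malchiodi–Montenegro [20] and Berti–Bolle [2]. Reducing identical structures to one profile by a time shift, and starting a Nash–Moser scheme from an accurate approximate solution, are used for leapfrogging vortices by Hassainia–Hmidi–Masmoudi [14] and García–Hassainia–Hmidi [12]. Our modulation analysis follows Weinstein [24] and [17].

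### 1.3. Sketch of the proof

Set $\varepsilon=L^{-1/2}$. The function $u$ must solve
$$F(u):=-i\varepsilon^3\dot u+Eu-\tfrac12\Delta u+(G_L*|u|^2)u=0.\tag{1.5}$$

◇ **Step 1: Approximate solution.** By modulating the path and the phase, we solve (1.5) up to an arbitrary power of $\varepsilon$ (Section 4).

◇ **Step 2: Monotonicity.** If $v$ is almost in the kernel of the linearized operator $\mathcal A$, then $\langle\partial_\omega\mathcal Av,v\rangle\le-c\|v\|^2$ (Section 5).

◇ **Step 3: Approximate inverse.** Monotonicity gives polynomial bounds for the inverses of the Galerkin truncations, for most $\omega$. The separation of resonant modes then allows us to cut off the solutions in Fourier space with a very small error (Section 6).

◇ **Step 4: Iteration.** A Nash–Moser scheme with geometrically growing cutoffs converges to a smooth solution (Section 7).

### 1.4. New difficulties compared to previous works

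▲ **No small coupling.** The potential in $\mathcal A$ has size one, while the spacing of the free spectrum tends to zero. So $\mathcal A$ is not a small perturbation of a diagonal operator.

▲ **Radiation force.** Changing $\omega$ moves the solitons at a rate of order $L$, so $\partial_\omega\mathcal A$ contains a large term of no definite sign. This term measures the force that the wave $v$ exerts on the solitons. A wave bouncing between two solitons could destroy monotonicity. We exclude this by splitting $v$ according to its angular momentum about a soliton. Fast or highly rotating waves are hardly deflected. The remaining waves either carry little energy or spread over almost all directions, and almost no ray on a flat torus meets a soliton again. No information on internal modes or embedded eigenvalues is needed.

## 2. The ground state

### 2.1. Notation

The unknowns live on $\mathbb T_N\times\mathbb M_L$, where $\mathbb T_N=\mathbb R/\frac{2\pi}N\mathbb Z$. Profiles live on $\mathbb T\times\mathbb R^3$. In both cases
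$$(f,g)=\operatorname{Re}\int f\bar g,\qquad \langle f,g\rangle=\int(f,g)\,d\varphi,\qquad \|f\|^2=\langle f,f\rangle,\qquad\|f\|_1^2=\|f\|^2+\|\nabla f\|^2,$$
where the first integral is over space. Operators are real-linear. The macroscopic variable is $x=y/L$.

A function or profile is *symmetric* if $u(\sigma\varphi+c,Ay)$ equals $u(\varphi,y)$ when $\sigma=1$ and $\overline{u(\varphi,y)}$ when $\sigma=-1$. The map $F$ preserves this class. Its derivative is self-adjoint and equals $F'(u)=\mathcal A_0+\mathcal V(u)$, where
$$\mathcal A_0v=-i\varepsilon^3\dot v+Ev-\tfrac12\Delta v,\qquad \mathcal V(u)v=(G_L*|u|^2)v+2u\,G_L*\operatorname{Re}(\bar uv).$$
Since $\|G_L\|_{L^1}\lesssim L^2$, we have $\|\mathcal V(u)\|\lesssim L^2\|u\|_\infty^2$, and a corresponding bound for differences.

Fix $r_0>0$ such that the balls of radius $10r_0$ about the points $q_j(\varphi;\omega)$ are always embedded in $\mathbb M$ and disjoint. Fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on $\{|x|\le1\}$ and supported in $\{|x|<2\}$, with $\sqrt{1-\chi^2}$ smooth. Put $\chi_r(z)=\chi(z/rL)$.

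### 2.2. Linearization at the soliton

Define
$$Ka=Q\,\big(|\cdot|^{-1}*(Qa)\big),\qquad \mathcal L_-=-\tfrac12\Delta+\mu+\Phi,\qquad\mathcal L_+=\mathcal L_--2K.$$
The operator $\mathcal Lw=\mathcal L_-w-K(w+\bar w)$ acts as $\mathcal L_+$ on real parts and as $\mathcal L_-$ on imaginary parts.

We use the following known facts [18, 19]. The function $Q$ is of Schwartz class and minimizes the energy at unit mass, so $\mathcal L_+\ge0$ on $Q^\perp$. Moreover $\mathcal L_-\ge0$, and
$$\ker\mathcal L_-=\mathbb RQ,\qquad \ker\mathcal L_+=\operatorname{span}\{\partial_1Q,\partial_2Q,\partial_3Q\}.$$
Note that $\Phi<0$, that $|\nabla\Phi|\lesssim\langle z\rangle^{-2}$, and that $K$ is Hilbert–Schmidt. By scaling, $\widetilde Q=\mu^{-1}(Q+\frac12z\cdot\nabla Q)$ satisfies
$$\mathcal L_+\widetilde Q=-Q,\qquad (Q,\widetilde Q)=1/(4\mu).$$

**Lemma 2.1.** *The inverse of $\mathcal L$ on $(\ker\mathcal L)^\perp$ is continuous in the Schwartz topology. Moreover, for $w\in H^1(\mathbb R^3)$,*
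$$(\mathcal Lw,w)\ge c\|w\|_{H^1}^2-C\big(|(w,Q)|^2+|(w,zQ)|^2+|(w,i\widetilde Q)|^2\big).\tag{2.1}$$

*Proof.* The operator $\mathcal L$ is a relatively compact perturbation of $-\frac12\Delta+\mu$. If $\mathcal Lw=f$, then $(-\frac12\Delta+\mu)w=f-\Phi w+K(w+\bar w)$. Each use of this identity gains two derivatives and one power of decay. This proves the first claim.

By relative compactness, (2.1) follows once $(\mathcal Lw,w)>0$ for all $w\ne0$ satisfying the three orthogonality conditions. The form is nonnegative on such $w=a+ib$. Suppose that it vanishes. Then $b\in\mathbb RQ$, so $b=0$. Also $\mathcal L_+a\in\mathbb RQ$, so $a$ is a combination of $\widetilde Q$ and the derivatives of $Q$. Orthogonality to $Q$ and $zQ$ gives $a=0$. ∎

## 3. Point-mass dynamics

In this section we construct the binaries of Corollary 1.1. Kepler ellipses are degenerate periodic orbits, but the box makes them precess at a rate that depends on the eccentricity.

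*Proof of Corollary 1.1, given Theorem 1.1.* For $\Lambda=\mathbb Z^3$, cubic symmetry and $\Delta H=-4\pi$ give $H(x)=H(0)-\frac{2\pi}3|x|^2+O(|x|^4)$. Let $\mathcal G$ be generated by the maps sending $(\varphi,x)$ to
$$(\varphi+\pi,-x),\qquad(\varphi,x^1,x^2,-x^3),\qquad(-\varphi,x^1,-x^2,x^3).$$
Symmetric loops are planar, and $r=2q$ solves $d^2r/dt^2=-2\nabla G(r)$ with $t=\varphi/\omega$. Suppose that a solution leaves the first axis perpendicularly at $t=0$ and crosses the second axis perpendicularly at $t=t_*$. By reflection, it gives a symmetric choreography with $\omega=\pi/(2t_*)$.

Put $r=a\rho(t')$ with $t'=\sqrt2a^{-3/2}t$. Then
$$\rho''=-\rho/|\rho|^3+\eta\big(\rho+O(a^2)\big),\qquad\eta=\tfrac{4\pi}3a^3,$$
where the remainder is estimated with all derivatives. Take the polar angle $\vartheta$ as the independent variable. The osculating semi-major axis $\mathsf A$, the eccentricity vector $\mathbf e$ and the quantity $\eta t'$ solve a system whose right side is $\eta$ times a smooth function, periodic in $\vartheta$.

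On a Kepler ellipse of eccentricity $e$, the time average of $|\rho|^2$ is $\mathsf A^2(1+\frac32e^2)$, and $e^2=1-\ell^2/\mathsf A$, where $\ell$ is the angular momentum. The precession rate is the derivative in $\ell$ of the averaged potential $-\frac\eta2\mathsf A^2(1+\frac32e^2)$. Hence the averaged system keeps $\mathsf A$ and $e=|\mathbf e|$ constant, and
$$\frac{d\arg\mathbf e}{d(\eta\vartheta)}=\tfrac32\mathsf A^3\sqrt{1-e^2},\qquad\frac{d(\eta t')}{d(\eta\vartheta)}=\mathsf A^{3/2}.$$

Let $\tau=\pi/(3\sqrt{1-e_*^2})$ and $\vartheta_n=\frac\pi2+2\pi n$, and choose $a$ so that $\eta\vartheta_n=\tau$. Start at the pericentre, on the positive first axis, with elements $(\mathsf A,e)$ near $(1,e_*)$. Let $\Psi_n(\mathsf A,e)$ be the value of $(\arg\mathbf e,\eta t')$ at $\vartheta_n$.

First-order periodic averaging [22, Chapter 2] approximates solutions by those of the averaged system on intervals of length $O(1/\eta)$. Applied to the system and its variational equation, it gives
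$$\Psi_n\to\big(\tfrac32\tau\mathsf A^3\sqrt{1-e^2},\ \tau\mathsf A^{3/2}\big)\quad\text{in }C^1.$$
The limit is a local diffeomorphism sending $(1,e_*)$ to $(\frac\pi2,\tau)$. So for large $n$ there are initial elements, tending to $(1,e_*)$, at which $\Psi_n=(\frac\pi2,\tau)$ and $D\Psi_n$ is invertible. The corresponding orbit is at its pericentre at the angle $\vartheta_n$, so it crosses the second axis perpendicularly. Along it, $(\mathsf A,e)\to(1,e_*)$ uniformly.

It remains to check nondegeneracy. By its symmetry at $t=0$, a symmetric solution of $\mathcal J\xi=0$ is the derivative of the orbit along some variation of $(\mathsf A,e)$. By its symmetry at $t_*$, this variation preserves the crossing time and the perpendicularity to first order. It therefore lies in $\ker D\Psi_n=\{0\}$. Taking $n$ large and $I$ small completes the proof. ∎

## 4. Modulation and approximate solution

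The purpose of this section is to solve (1.5) to arbitrary order. Since the solitons are time shifts of one another, we need only one profile.

### 4.1. Symmetry reduction

Let $p$ be a symmetric loop close to $q$, and set
$$z=y-Lp(\varphi),\qquad\Theta=\varepsilon\dot p\cdot z+\theta(\varphi).$$
We look for an approximate solution $u_\varepsilon$ equal to the sum of the $N$ time shifts of
$$e^{i\Theta}\chi_{r_0}(z)U(\varphi,z).\tag{4.1}$$
Near the first soliton, the potential created by a density $\varrho(\varphi,z)$ and its shifts is $-|\cdot|^{-1}*\varrho+W[\varrho]$, where
$$W[\varrho](\varphi,z)=\varepsilon^2\!\int\! H\big(\varepsilon^2(z-z')\big)\varrho(\varphi,z')\,dz'+\varepsilon^2\sum_{j=1}^{N-1}\int\! G\big(p-p_j+\varepsilon^2(z-z')\big)\varrho_j(\varphi,z')\,dz'.$$
In this formula we cut off $H$ outside $\{|x|\le5r_0\}$ and $G$ within distance $r_0$ of $\Lambda$, using radial cutoffs. This changes nothing for $|z|,|z'|\le2r_0L$, and defines $W$ on all of $\mathbb R^3$.

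Given a real function $m(\varphi)$, define the constant $E$ and the zero-mean function $\theta$ by
$$E+\varepsilon^3\dot\theta=\mu+m+\tfrac12\varepsilon^2|\dot p|^2-W[|U|^2](\varphi,0).\tag{4.2}$$
A direct computation shows that near the first soliton $F(u_\varepsilon)=e^{i\Theta}\mathcal R$, up to terms coming from the cutoff, where
$$\mathcal R=-i\varepsilon^3\dot U-\tfrac12\Delta U+(\mu+m+P)U-(|\cdot|^{-1}*|U|^2)U,$$
$$P=W[|U|^2](\varphi,z)-W[|U|^2](\varphi,0)+\varepsilon^4\ddot p\cdot z.$$

### 4.2. Approximate solution

In the next statement, profiles are estimated in the Schwartz class, and all estimates hold with any number of derivatives in $(\varphi,\omega)$.

**Proposition 4.1.** *For every $k\ge6$ there are symmetric $p,m,U$, polynomial in $\varepsilon$ and smooth in $(\varphi,\omega)$, such that*
$$p=q+O(\varepsilon^3),\quad m=O(\varepsilon^6),\quad U=Q+O(\varepsilon^6),\quad (U,U)=1+O(\varepsilon^k),\quad\mathcal R=O(\varepsilon^k).$$

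*Proof.* For $k=6$ take $(p,m,U)=(q,0,Q)$. By (1.3),
$$P=\tfrac12\varepsilon^6z\cdot Bz+O(\varepsilon^8\langle z\rangle^3),\qquad B=\nabla^2H(0)+\sum_{j\ge1}\nabla^2G(q-q_j),$$
and $\mathcal R=PQ$.

Suppose that the statement holds for $k$, and write $\mathcal R=\varepsilon^kr+O(\varepsilon^{k+1})$. The identity $2(\mathcal R,iU)=-\varepsilon^3\omega\partial_\varphi(U,U)$ gives $(r,iQ)=0$. Adding $(\varepsilon^{k-4}p_*,\varepsilon^km_*,\varepsilon^kU_*)$ to $(p,m,U)$ changes $r$ into
$$r+\mathcal LU_*+m_*Q+(\mathcal Jp_*)\cdot zQ.\tag{4.3}$$
On symmetric loops, $\mathcal J$ is Fredholm of index zero and injective. So we can solve $\mathcal Jp_*=2(r,\nabla Q)$. Then $r+(\mathcal Jp_*)\cdot zQ$ is orthogonal to $\ker\mathcal L$, and (4.3) vanishes for
$$U_*=-\mathcal L^{-1}\big(r+(\mathcal Jp_*)\cdot zQ\big)+m_*\widetilde Q.$$
Since $(Q,\widetilde Q)\ne0$, exactly one choice of $m_*$ removes the term of order $\varepsilon^k$ from $(U,U)$. All these choices respect the symmetry.

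For $k=6$ the function $r$ is even in $z$, so $p_*=0$. Hence $p=q+O(\varepsilon^3)$. ∎

From now on $k\ge10$ is fixed; it will be chosen in Section 7. By (4.2), $E-\mu=O(\varepsilon^2)$ and $\varepsilon\theta=O(1)$, with all derivatives, and $\theta(\sigma\varphi+c)=\sigma\theta(\varphi)$. Thus $u_\varepsilon$ is symmetric. The cutoff errors are $O(\varepsilon^\infty)$, so
$$\|F(u_\varepsilon)\|+\|\partial_\omega[F(u_\varepsilon)]\|\lesssim\varepsilon^{k-2},\qquad\|\partial^\alpha_{\omega,\varphi,x}u_\varepsilon\|_\infty\lesssim_\alpha L^{|\alpha|}.\tag{4.4}$$
Moreover $u_\varepsilon$ satisfies (1.4).

## 5. Linearization

Write $\mathcal V=\mathcal V(u_\varepsilon)$ and $\mathcal A=\mathcal A_0+\mathcal V$. This section is devoted to the following result.

**Proposition 5.1.** *There is $c>0$ such that, for small $\varepsilon$ and all $\omega\in I$, every smooth symmetric $v$ with $\|\mathcal Av\|\le\varepsilon^8\|v\|_1$ satisfies*
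$$\langle\partial_\omega\mathcal A\,v,v\rangle\le-c\|v\|_1^2.$$

Throughout the section we consider a sequence of triples $(\varepsilon,\omega,v)$, with $v$ smooth and symmetric, such that
$$\varepsilon\to0,\qquad\omega\to\omega_*,\qquad\|v\|_1=1,\qquad\|\mathcal Av\|\le\varepsilon^8.$$
It suffices to show that $\langle\partial_\omega\mathcal Av,v\rangle$ has a negative upper limit along a subsequence.

### 5.1. Modulation equations

Define the symmetric profile
$$w=\chi_{r_0}\tilde v,\qquad\tilde v(\varphi,z)=e^{-i\Theta}v(\varphi,Lp(\varphi)+z).$$
As $\varphi$ runs over $\mathbb T$, it describes $v$ near all $N$ solitons over $\mathbb T_N$.

**Lemma 5.1.** *The functions $(w,Q)$, $(w,zQ)$ and $(w,i\widetilde Q)$ are $O(\varepsilon)$ in $L^2(\mathbb T)$. Moreover $g:=-i\varepsilon^3\dot w+\mathcal Lw$ satisfies*
$$\|g\|\lesssim\varepsilon^2,\qquad\|\mathbf 1_{\{|z|\le2rL\}}\,g\|\lesssim\varepsilon^2r^2+\varepsilon^4\quad(0<r\le r_0/2).\tag{5.1}$$

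*Proof.* Let
$$\mathbf Lw=-i\varepsilon^3\dot w-\tfrac12\Delta w+(\mu+m+P)w-(|\cdot|^{-1}*|U|^2)w-2\big(|\cdot|^{-1}*\operatorname{Re}(\bar Uw)\big)U,$$
and $Z=2W[\operatorname{Re}(\bar Uw)]$. The computation of Section 4.1 gives
$$\mathbf Lw+ZU=[-\tfrac12\Delta,\chi_{r_0}]\tilde v+O(\varepsilon^8)\quad\text{in }L^2.\tag{5.2}$$
The commutator is $O(\varepsilon^2)$ in $L^2$ and vanishes for $|z|\le r_0L$.

For a Schwartz profile $\zeta$ we have $\varepsilon^3\omega\partial_\varphi(w,i\zeta)=(\mathbf Lw,\zeta)-(w,\mathbf L\zeta)$. We use this with the identities
$$\mathbf L(iU)=i\mathcal R,\qquad\mathbf L(izU)=iz\mathcal R-i\nabla U,$$
$$\mathbf L\nabla U=\nabla\mathcal R-(\nabla P)U,\qquad\mathbf L\widetilde Q=-Q+O(\varepsilon^6).$$
Put $n=(w,U)$, $\alpha=(w,i\widetilde Q)$, $\xi=(w,zU)$ and $\beta=(w,i\nabla U)$. With errors in $L^2(\mathbb T)$, we obtain
$$\varepsilon^3\dot n=O(\varepsilon^8),\qquad\varepsilon^3\dot\alpha=n-(ZU,\widetilde Q)+O(\varepsilon^6),\tag{5.3}$$
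$$\varepsilon^3\dot\xi=-\beta+O(\varepsilon^8),\qquad\varepsilon^3\dot\beta=\tfrac12\int\nabla Z\,|U|^2+(w,U\nabla P)+O(\varepsilon^8).\tag{5.4}$$

Taylor expansion of $W$ gives $\|ZU\|\lesssim\varepsilon^2\|n\|_{L^2}+\varepsilon^4$. By (5.3), $n$ is constant up to $O(\varepsilon^5)$, and its mean is $O(\varepsilon^2\|n\|_{L^2}+\varepsilon^4)$. Hence $n=O(\varepsilon^4)$, $\|ZU\|\lesssim\varepsilon^4$ and $\dot\alpha=O(\varepsilon)$. A time-reversing element of $\mathcal G$ changes the sign of $\alpha$. So $\alpha$ has zero mean, and $\alpha=O(\varepsilon)$.

Expanding once more, and using $n=O(\varepsilon^4)$, we find
$$\tfrac12\int\nabla Z\,|U|^2=-\varepsilon^6\Big(\nabla^2H(0)\xi+\sum_{j\ge1}\nabla^2G(q-q_j)\xi_j\Big)+O(\varepsilon^7).$$
Also $\nabla P=\varepsilon^6Bz+O(\varepsilon^7\langle z\rangle^2)$. Thus (5.4) gives $\mathcal J\xi=O(\varepsilon)$ in $H^{-1}(\mathbb T)$. The loop $\xi$ is symmetric, so $\xi=O(\varepsilon)$ by nondegeneracy. This proves the first claim.

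Finally, (5.2) now reads $g=-Pw+[-\frac12\Delta,\chi_{r_0}]\tilde v+O(\varepsilon^4)$. Since $|P|\lesssim\varepsilon^6\langle z\rangle^2$, we get (5.1). ∎

### 5.2. Partial waves

Expand $w=\sum_\nu w_\nu(z)e^{i\nu\varphi}$, and expand each $w_\nu$ in spherical harmonics of degree $l$. Put
$$e_\nu=\varepsilon^3\omega\nu,\qquad\kappa_\nu=\sqrt{2(|e_\nu|-\mu)_+}\,.$$
Given a large number $\Gamma$, let $w^\sharp$ be the sum of the components with $\kappa_\nu(l+1)\ge\Gamma$, and let $w^\flat=w-w^\sharp$. These orthogonal projections commute with conjugation, $\Delta$, $\mathcal L$, $\partial_\varphi$ and multiplication by radial functions.

The next estimate uses a weighted radial energy in the manner of Kato [16].

**Lemma 5.2.** *For $\Gamma$ large, $\|\langle z\rangle^{-1}w^\sharp\|^2\le C(\Gamma^{-1}\varepsilon^2+\varepsilon^4)$, with $C$ independent of $\Gamma$.*

*Proof.* Fix $\nu>0$ and a real normalized spherical harmonic $Y$ of degree $l$, with $\kappa(l+1)\ge\Gamma$ for $\kappa=\kappa_\nu$. Let $a,\tilde a,f,\tilde f$ be the components along $Y$ of $\overline{w_{-\nu}},\,w_\nu,\,\overline{g_{-\nu}},\,g_\nu$. Then
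$$(-\tfrac12\Delta+\Phi-\tfrac12\kappa^2)a=K(a+\tilde a)+f,\qquad(\mathcal L_-+e_\nu-K)\tilde a=Ka+\tilde f.$$
Either $\kappa$ or $l+1$ is at least $\sqrt\Gamma$. Since $K$ is compact, its norm in degree $l$ tends to zero as $l\to\infty$. In both cases $e_\nu-K\ge\mu/2$ on this component, so
$$\|\tilde a\|_{L^2}\lesssim\|\langle z\rangle^{-1}a\|_{L^2}+\|\tilde f\|_{L^2}.\tag{5.5}$$

With $\rho=|z|$, write $a=bY/\rho$, $K(a+\tilde a)=f_1Y/\rho$ and $f=f_2Y/\rho$. Let $\lambda=l(l+1)$ and
$$\mathcal K=|b'|^2+(\kappa^2-2\Phi-\lambda\rho^{-2})|b|^2.$$
The equation for $a$ gives
$$\mathcal K'=2(\lambda\rho^{-3}-\Phi')|b|^2-4\operatorname{Re}\big((f_1+f_2)\overline{b'}\big).$$
Take the weight $\eta=\rho/(\rho+\rho_0)$ with $\rho_0=1+(l+1)/\kappa$. We have $\int_0^\infty(\eta\mathcal K)'=0$. Since $\eta'\le\eta/\rho$ and $\Phi<0$, it follows that
$$\int\eta'|b'|^2+\int\Big(\kappa^2\eta'+\frac{\lambda\eta}{\rho^3}\Big)|b|^2\le C\int\frac{|b|^2}{\langle\rho\rangle^2}+4\int\eta\,(|f_1|+|f_2|)\,|b'|.\tag{5.6}$$

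The weight in the second integral is at least $\Gamma/(8\langle\rho\rangle^2)$, as three cases show.

- If $\rho\ge\rho_0$, then $\kappa^2\eta'\ge\kappa(l+1)/(4\rho^2)$.
- If $\rho\le\rho_0$ and $\kappa\le l+1$, then $l\ge1$ and $\lambda\eta\rho^{-3}\ge\kappa l/(4\rho^2)$.
- If $\rho\le\rho_0$ and $\kappa>l+1$, then $\rho_0\le2$ and $\kappa^2\eta'\ge\kappa^2/8$.

Since $\eta^2\le\rho^2\eta'$, we have $4\eta|f_1||b'|\le\eta'|b'|^2+4\rho^2|f_1|^2$. Moreover $\int\rho^2|f_1|^2\lesssim\|\langle z\rangle^{-1}(a+\tilde a)\|_{L^2}^2$. For large $\Gamma$, (5.5) and (5.6) therefore give
$$\|\langle z\rangle^{-1}a\|_{L^2}^2+\|\tilde a\|_{L^2}^2\lesssim\Gamma^{-1}\|f\|_{L^2}\|\nabla a\|_{L^2}+\|\tilde f\|_{L^2}^2.$$
We conclude by summing over $\nu$ and $Y$ and using (5.1). ∎

To treat $w^\flat$ we use semiclassical measures [13], with small parameter $1/L$ and with $\varphi$ as an additional variable. We recall the facts needed. Along a subsequence, a bounded sequence $f$ in $L^2$ has a finite positive measure $\mathfrak m_f$ such that
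$$\langle a(\varphi,z/L,-i\nabla)f,f\rangle\to\int a(\varphi,x,\mathsf k)\,d\mathfrak m_f\qquad\text{for real }a\in C_c^\infty.$$
A pair of sequences has a positive semidefinite matrix of measures. Its off-diagonal entry vanishes if the two diagonal entries are mutually singular. If, in addition, both sequences are bounded in $\|\cdot\|_1$ and supported in $\{|z|\le CL\}$, their scalar product then tends to zero.

**Lemma 5.3.** *For fixed $\Gamma$ and $r$, we have $\|\mathbf 1_{\{rL\le|z|\le2rL\}}\nabla w^\flat\|\to0$.*

*Proof.* It is enough to argue along subsequences. Let $\zeta$ be a radial cutoff in $z/L$, equal to $1$ on this shell and vanishing near the origin. Fix $\delta>0$ and split $w^\flat=w^1+w^2$, where $w^1$ contains the components with $\kappa_\nu\le\delta$. Those of $w^2$ satisfy $\delta<\kappa_\nu<\Gamma$ and $l<\Gamma/\delta$. For $\iota=1,2$, estimate (5.1) and the decay of $\Phi$ and $Q$ give
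$$\sum_\nu\big\|(-\tfrac12\Delta+\mu+e_\nu)(\zeta w^\iota_\nu)\big\|_{L^2}^2=O(\varepsilon^4).\tag{5.7}$$
Since $\mu+e_\nu\ge-\frac12\kappa_\nu^2$, pairing with $\zeta w^\iota_\nu$ yields
$$\|\nabla(\zeta w^1)\|\le C\delta+o(1),\qquad\|\nabla(\zeta w^2)\|\le\Gamma\|\zeta w^2\|+o(1).$$
As $\delta$ is arbitrary, it remains to prove that $\|\zeta w^2\|^2=\langle\zeta w^2,\zeta w\rangle\to0$. We show that the measures of $\zeta w^2$ and $\zeta w$ are mutually singular.

Write $q=q(\cdot;\omega_*)$. Let $D_\varphi\subset\mathbb S^2$ be the countable set of directions $\vartheta$ for which the open ray $q(\varphi)+(0,\infty)\vartheta$ meets one of the sets $q_j(\varphi)+\Lambda$, $0\le j<N$. Define the Borel set
$$\mathcal Z=\{(\varphi,x,\mathsf k):\ x\ne0,\ \mathsf k\ne0,\ x\times\mathsf k=0,\ x/|x|\notin D_\varphi\}.$$

*The measure of $f=\zeta w^2$ is carried by $\mathcal Z$.* It vanishes near $x=0$ because of $\zeta$, and on $\{|\mathsf k|<\delta/2\}$ by (5.7). The degrees $l$ are bounded, so $z\times\nabla f$ is bounded in $L^2$. This gives $x\times\mathsf k=0$ on the support. Boundedness of the degrees also gives
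$$|f(\varphi,\rho\vartheta)|^2\le C\int_{\mathbb S^2}|f(\varphi,\rho\vartheta')|^2\,d\vartheta'.$$
So the $(\varphi,x)$-marginal is dominated by a rotation-invariant measure. Hence it does not charge $\{x\neq 0,\ x/|x|\in D_\varphi\}$.

*The measure of $\zeta w$ vanishes on $\mathcal Z$.* Up to a cutoff and the translation by $q(\varphi)$, it is the measure $\mathfrak m_v$ on $\mathbb T\times\mathbb M\times\mathbb R^3$. Let $\mathcal O$ be the open set where $x\ne q_j(\varphi)$ for all $j$. For real $a\in C_c^\infty(\mathcal O)$, let $\mathsf B$ be a self-adjoint quantization of $a$, localized in space near its support. Then $\langle\mathcal Av,iL\mathsf Bv\rangle\to0$.

In this pairing the time derivative contributes $O(\varepsilon^3L)=O(\varepsilon)$. Near the support of $a$, the potential $G_L*|u_\varepsilon|^2$ is $L^{-1}$ times a function of $x$ bounded in $C^\infty$, and $u_\varepsilon=O(\varepsilon^\infty)$. So $\mathcal V$ contributes $O(L^{-1})$. Only the Laplacian remains, and we get
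$$\mathsf k\cdot\nabla_x\mathfrak m_v=0\quad\text{in }\mathcal O.\tag{5.8}$$
For a bounded interval $J\subset(0,\infty)$, consider
$$\mathcal Z^\pm_J=\{(\varphi,\ q(\varphi)+\rho\vartheta \bmod\Lambda,\ \pm\kappa\vartheta):\ \rho\in J,\ \kappa>0,\ \vartheta\notin D_\varphi\}.$$
For $t>0$, the flow $x\mapsto x\pm t\mathsf k/|\mathsf k|$ carries $\mathcal Z^\pm_J$ onto $\mathcal Z^\pm_{J+t}$ without leaving $\mathcal O$. By (5.8), these sets have equal measure. Disjoint intervals give disjoint sets, because $D_\varphi$ contains all lattice directions. Since $\mathfrak m_v$ is finite, $\mathfrak m_v(\mathcal Z^\pm_J)=0$. ∎

### 5.3. Vanishing of the radiation force

For a vector field $X(\varphi,x)$ bounded in $C^\infty(\mathbb T_N\times\mathbb M)$, put
$$S_X=LX\cdot\nabla_y+\tfrac12\operatorname{div}_xX,\qquad\mathcal T(X)=\operatorname{Re}\sum_{a,b}\iint\partial_{x^a}X^b\,\partial_av\,\overline{\partial_bv}\,dy\,d\varphi.$$
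The operator $S_X$ is skew-adjoint, and integration by parts gives
$$\langle\mathcal A_0v,S_Xv\rangle=\tfrac12\mathcal T(X)+O(\varepsilon).\tag{5.9}$$
The main error comes from the time derivative and has size $\varepsilon^3L$. For $0<r\le4r_0$, define
$$X_r=\sum_j\chi\Big(\frac{x-p_j}r\Big)\,\partial_\omega p_j.$$

**Lemma 5.4.** $\mathcal T(X_{4r_0})\to0$.

*Proof.* Fix $r\le r_0/2$. The field $X=X_{4r_0}-X_r$ vanishes near the solitons. On its support, $\nabla(G_L*|u_\varepsilon|^2)=O(L^{-2})$ and $u_\varepsilon=O(\varepsilon^\infty)$. Hence $\langle\mathcal Vv,S_Xv\rangle\to0$. Since $\langle\mathcal Av,S_Xv\rangle\to0$, (5.9) gives $\mathcal T(X)\to0$. Therefore
$$\mathcal T(X_{4r_0})=\mathcal T_r[w]+o(1),\qquad\mathcal T_r[w]:=L\operatorname{Re}\iint(\nabla\chi_r\cdot\nabla w)(\partial_\omega p\cdot\nabla\bar w)\,dz\,d\varphi.$$
By Lemma 5.3, $\mathcal T_r[w]=\mathcal T_r[w^\sharp]+o(1)$.

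Now pair the equation $-i\varepsilon^3\dot w^\sharp+\mathcal Lw^\sharp=g^\sharp$ with
$$L\,\partial_\omega p\cdot\big(\chi_r\nabla w^\sharp+\tfrac12w^\sharp\nabla\chi_r\big).$$
As in (5.9), the terms with constant coefficients give $\frac12\mathcal T_r[w^\sharp]+o(1)$. After integration by parts, the terms containing $\Phi$ and $K$ are $O(L\|\langle z\rangle^{-1}w^\sharp\|^2)$. By (5.1), the right side contributes $O(r^2)+o(1)$. With Lemma 5.2, we obtain
$$\limsup|\mathcal T(X_{4r_0})|\le C(\Gamma^{-1}+r^2),$$
where $C$ does not depend on $\Gamma$ or $r$. Let $\Gamma\to\infty$ and $r\to0$. ∎

### 5.4. Proof of Proposition 5.1

We have $\partial_\omega\mathcal A=-i\varepsilon^3\partial_\varphi+\partial_\omega\mathcal V+O(\varepsilon^2)$, and we treat the two main terms in turn.

Let $\mathcal H(v)=\mu\|v\|^2+\frac12\|\nabla v\|^2+\langle\mathcal Vv,v\rangle$. Let $\chi_\infty$ complete the $N$ translates of $\chi_{r_0}$ to a partition of unity whose squares sum to $1$. Localizing gives
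$$\mathcal H(v)=\langle\mathcal Lw,w\rangle+\mu\|\chi_\infty v\|^2+\tfrac12\|\nabla(\chi_\infty v)\|^2+O(\varepsilon).$$
By (2.1) and Lemma 5.1, $\mathcal H(v)\ge c-O(\varepsilon)$. Since $\langle\mathcal Av,v\rangle\to0$,
$$\langle-i\varepsilon^3\partial_\varphi v,v\rangle=-\omega^{-1}\mathcal H(v)+o(1)\le-c\,\omega_*^{-1}+o(1).\tag{5.10}$$

For the second term, take $X=X_{4r_0}$ and
$$S=S_X-i\sum_j\chi\Big(\frac{x-p_j}{4r_0}\Big)\partial_\omega\theta_j.$$
By (4.1), $\partial_\omega u_\varepsilon=-Su_\varepsilon+O(\varepsilon)$, where the remainder decays rapidly away from the solitons.

Put $\mathcal Q(u,v)=\langle\mathcal V(u)v,v\rangle$ and $\varrho=\operatorname{Re}(\bar u_\varepsilon v)$. For all $f_1,f_2$ we have
$$\operatorname{Re}\big(\overline{Sf_1}\,f_2+\bar f_1\,Sf_2\big)=\operatorname{div}_y\big(LX\operatorname{Re}(\bar f_1f_2)\big).$$
Hence $\partial_u\mathcal Q[Su_\varepsilon]+\partial_v\mathcal Q[Sv]$ equals
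$$-\iiint L\big(X(y/L)-X(y'/L)\big)\cdot\nabla G_L(y-y')\,\big(|u_\varepsilon(y)|^2|v(y')|^2+2\varrho(y)\varrho(y')\big)\,dy\,dy'\,d\varphi.$$
If $y\in\operatorname{supp}u_\varepsilon$, the first factor vanishes unless $y'$ is at distance at least $2r_0L$ from $y$. At such distances $\nabla G_L=O(L^{-2})$. So the integral is $O(\varepsilon^2)$, and
$$\langle\partial_\omega\mathcal V\,v,v\rangle=2\langle\mathcal Vv,Sv\rangle+O(\varepsilon)=-2\langle\mathcal A_0v,Sv\rangle+O(\varepsilon).$$
Since $\varepsilon\theta$ is bounded with all derivatives, the phase part of $S$ contributes $O(\varepsilon^{-1}L^{-1})=O(\varepsilon)$ to the last pairing. By (5.9) and Lemma 5.4,
$$\langle\partial_\omega\mathcal V\,v,v\rangle=-\mathcal T(X)+O(\varepsilon)\to0.$$
Together with (5.10), this proves the proposition. ∎

## 6. Invertibility of the linearized operator

We now turn monotonicity into an approximate right inverse. The Fourier modes are $e^{i(\nu\varphi+\mathsf k\cdot y/L)}$, with $\mathsf n=(\nu,\mathsf k)\in N\mathbb Z\times\Lambda^*$. Let $\Pi_M$ project onto $\{|\mathsf n|\le M\}$, and let $\widehat\Pi_M$ project onto the larger set $\{|\mathsf k|\le M,\ |\nu|\le M^3\}$. Both preserve symmetry. All operators below are restricted to symmetric functions, and $L$ is large.

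### 6.1. Galerkin truncations

**Lemma 6.1.** *Let $M\ge L^{20}$. Let $\mathcal D(\omega)$, $\omega\in I$, be self-adjoint operators whose norms and Lipschitz constant are at most $\varepsilon^9$. Then the set of $\omega$ for which $\widehat\Pi_M(\mathcal A+\mathcal D)$, acting on the range of $\widehat\Pi_M$, has an eigenvalue in $(-M^{-8},M^{-8})$ has measure at most $M^{-1}$.*

*Proof.* Let $v$ be an eigenvector for such an eigenvalue, with $\|v\|=1$. Then $\|\widehat\Pi_M\mathcal Av\|\le2\varepsilon^9$, and hence $\|\partial_\varphi v\|\lesssim\varepsilon^{-3}M^2$. It follows that $\|\partial_\varphi(\mathcal Vv)\|\lesssim L^4M^2$. Also $\|\nabla(\mathcal Vv)\|\lesssim L^2\|v\|_1$. Therefore
$$\|(1-\widehat\Pi_M)\mathcal Av\|=\|(1-\widehat\Pi_M)\mathcal Vv\|\lesssim L^4M^{-1}\|v\|_1.$$
So Proposition 5.1 applies to $v$.

There are $O(M^6)$ ordered eigenvalues, and each is Lipschitz in $\omega$. For almost every $\omega$, the derivative of an eigenvalue equals $\langle\partial_\omega(\mathcal A+\mathcal D)v,v\rangle$ for some unit eigenvector $v$. Thus each eigenvalue has derivative at most $-c/2$ while it lies in $(-M^{-8},M^{-8})$. It stays there on a set of measure $O(M^{-8})$. The total measure is $O(M^{-2})$. ∎

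### 6.2. Cutting between resonant clusters

We use the following result, due to Bourgain [5] for the square lattice and to Berti–Maspero [3, Section 2] in general.

> There is $C_1=C_1(\Lambda)$ with the following property. If $\mathsf b\ge2$ and $\mathsf k_0,\dots,\mathsf k_J$ are distinct points of $\Lambda^*$ with $|\mathsf k_{i+1}-\mathsf k_i|+\big||\mathsf k_{i+1}|^2-|\mathsf k_i|^2\big|\le\mathsf b$ for all $i$, then $J\le\mathsf b^{C_1}$.

Put $\delta_0=1/(3C_1+4)$.

**Lemma 6.2.** *Assume that $R=\lfloor M^{\delta_0}\rfloor\ge L^6$. There are symmetry-preserving Fourier multipliers $\Xi(\omega)$, of norm at most $1$ and Lipschitz constant $O(M)$, such that $\Xi\Pi_M=\Pi_M$ and $\Pi_{2M}\Xi=\Xi$, with the following property.*

*Let $u=u'+u''$, where $u'=\Pi_{R/2}u'$ and $\|u\|_\infty,\|u'\|_\infty\le2\|Q\|_\infty$. If $g$ is a trigonometric polynomial with $(\Pi_{2M}-\Pi_M)F'(u)g=0$, then*
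$$\|[\mathcal V(u),\Xi]g\|\lesssim L^2\big(2^{-R}+\|u''\|_\infty\big)\|g\|.\tag{6.1}$$

*Proof.* Fix $\omega_0\in I$. We construct a projection that works for $|\omega-\omega_0|\le1/M$. Since (6.1) is stable under convex combinations, a piecewise linear partition of unity in $\omega$ then gives $\Xi$.

Define the resonant set
$$\Sigma=\Big\{\mathsf n:\ \big|\varepsilon^3\omega_0|\nu|-\tfrac12\varepsilon^4|\mathsf k|^2\big|\le L^3+1\Big\}.$$
If two points of $\Sigma$ are within distance $4R^2$, their spatial parts satisfy the hypothesis of the quoted result with $\mathsf b=R^3$. Consider a chain of such jumps, and erase the loops from its spatial part. Between its ends, $\mathsf k$ and $|\mathsf k|^2$ change by at most $R^{3C_1+3}$. By the definition of $\Sigma$, the same bound holds for $|\nu|$.

Let $\mathcal X$ consist of the ball $\{|\mathsf n|\le M\}$ and of all points of $\Sigma$ that can be reached from it by jumps of length at most $4R^2$ through $\Sigma$. Put $d(\mathsf n)=\operatorname{dist}(\mathsf n,\mathcal X)$. Then $\{d\le4R^2\}$ lies in the ball of radius $2M$, and $\{0<d\le4R^2\}$ does not meet $\Sigma$. The function $d$ is invariant under $(\nu,\mathsf k)\mapsto(\pm\nu,\pm A\mathsf k)$. Let $\Xi$ project onto $\{d\le2R^2\}$, and let $\pi_j$ project onto $\{|d-2R^2|\le jR\}$ for $1\le j\le R$.

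On the range of $\pi_R$, the symbol of $\mathcal A_0-E$ has modulus at least $L^3$. Also $\pi_jF'(u)g=0$. The operator $\mathcal V(u')$ moves Fourier modes by at most $R$, up to the reflection $\mathsf n\mapsto-\mathsf n$. Hence, for $j<R$,
$$\|\pi_jg\|\le\tfrac12\|\pi_{j+1}g\|+\|u''\|_\infty\|g\|.$$
Iterating gives $\|\pi_1g\|\le2(2^{-R}+\|u''\|_\infty)\|g\|$. Finally,
$$[\mathcal V(u'),\Xi]=[\mathcal V(u'),\Xi]\pi_1,\qquad\|\mathcal V(u)-\mathcal V(u')\|\lesssim L^2\|u''\|_\infty,$$
and (6.1) follows. ∎

## 7. Main result: construction of the solutions

We fix integers in the following order:
$$a_0\ge10+11/\delta_0,\qquad b_0\ge\max(s,20,7/\delta_0),\qquad k=2a_0b_0+10.$$
In particular $a_0\ge54$. Set $M_n=6^nL^{b_0}$. Below, $\operatorname{Lip}f$ is the Lipschitz constant of $f$ with respect to $\omega$ in the norm $\|\cdot\|$, and $\operatorname{Lip}_\infty f$ is the one in the supremum norm. Implicit constants do not depend on $n$ or $L$.

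### 7.1. Nash–Moser scheme

**Proposition 7.1.** *For large $L$ there are compact sets $I=I_0\supset I_1\supset\cdots$ and symmetric functions $u_n=\Pi_{M_n}u_n$, defined for $\omega\in I_n$, with $u_0=\Pi_{M_0}u_\varepsilon$, such that $r_n=F(u_n)$ and $h_n=u_{n+1}-u_n$ satisfy*
$$\|r_n\|\le M_n^{-a_0},\qquad\operatorname{Lip}r_n\le M_n^{21-a_0},\tag{7.1}$$
$$\|h_n\|_\infty\lesssim M_n^{10}\|r_n\|,\qquad\operatorname{Lip}_\infty h_n\lesssim M_n^{31-a_0},\tag{7.2}$$
$$\|r_{n+1}\|\le2M_n^{-1}\|r_n\|,\qquad|I_n\setminus I_{n+1}|\le M_{n+1}^{-1}.\tag{7.3}$$

*Proof.* ◇ *Initialization.* By (4.4), for $M\ge L^2$ the Fourier coefficients of $u_\varepsilon$ and $\partial_\omega u_\varepsilon$ with $|\mathsf n|>M$ have sum $O(M^{-\infty})$, even with polynomial weights. The choice of $k$ then gives (7.1) for $n=0$.

◇ *Definition of the correction.* Assume that (7.1) holds up to the index $n$, and that (7.2) holds for smaller indices. Then $u_n-u_\varepsilon$ and its Lipschitz constant are at most $M_0^{-1}$ in the supremum norm. So $\mathcal D=\mathcal V(u_n)-\mathcal V(u_\varepsilon)$ has norm and Lipschitz constant at most $\varepsilon^9$ on $I_n$. Extend it to $I$ with the same bounds, affinely across the gaps and by constants at the ends.

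Put $M=3M_n$, so that $2M=M_{n+1}$. Let $\mathcal B$ be the operator $\widehat\Pi_{2M}F'(u_n)$ on the range of $\widehat\Pi_{2M}$. By Lemma 6.1, the compact set
$$I_{n+1}=\{\omega\in I_n:\ \mathcal B\text{ is invertible and }\|\mathcal B^{-1}\|\le M_{n+1}^8\}$$
satisfies the measure bound in (7.3). Since $\operatorname{Lip}\mathcal B\lesssim M^3$, we have $\operatorname{Lip}\mathcal B^{-1}\lesssim M^{19}$ on $I_{n+1}$.

The nonlinearity is cubic, so $r_n=\Pi_Mr_n$. With $\Xi$ from Lemma 6.2, define
$$h_n=-\Xi\mathcal B^{-1}r_n.$$
This function has $O(M^4)$ Fourier modes, so $\|h_n\|_\infty\lesssim M^2\|h_n\|$, and similarly for differences in $\omega$. This gives (7.2).

◇ *The new error.* Since $\Xi F'(u_n)\mathcal B^{-1}r_n=r_n$, we have
$$r_{n+1}=-\mathcal E_nr_n+\mathcal N_n,\qquad\mathcal E_n=[\mathcal V(u_n),\Xi]\,\mathcal B^{-1}\Pi_M,$$
where $\mathcal N_n$ collects the terms that are quadratic or cubic in $h_n$.

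We apply Lemma 6.2 with $u=u_n$ and
$$u'=\Pi_{R/2}u_0+\sum_{j<n,\ M_{j+1}\le R/2}h_j.$$
By (7.1) and (7.2), $\|u_n-u'\|_\infty\lesssim R^{10-a_0}$. Every $g=\mathcal B^{-1}\Pi_Mf$ satisfies the hypothesis of that lemma. Therefore
$$\|\mathcal E_n\|\lesssim L^2R^{10-a_0}M^8\lesssim M^{-2}.$$
We also have the crude bound $\operatorname{Lip}\mathcal E_n\lesssim M^{20}$. The nonlinear terms satisfy
$$\|\mathcal N_n\|\lesssim L^2\|h_n\|_\infty\|h_n\|\lesssim M^{19}\|r_n\|^2,\qquad\operatorname{Lip}\mathcal N_n\lesssim M^{40-2a_0}.$$
These estimates give the first bound in (7.3), as well as $\operatorname{Lip}r_{n+1}\lesssim M_n^{20-a_0}$. For large $L$, (7.1) follows at the index $n+1$. ∎

### 7.2. Cantor set measure and conclusion

*Proof of Theorem 1.1.* Let $\mathcal C_L=\bigcap_nI_n$. This set is compact, and by (7.3),
$$|I\setminus\mathcal C_L|\le\sum_{n\ge1}M_n^{-1}\le L^{-b_0}\le L^{-s}.$$
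Let $\omega\in\mathcal C_L$. By (7.3), $\|r_n\|$ decays faster than any power of $M_n$, and by (7.2) so does $\|h_n\|_\infty$. Since $h_n=\Pi_{M_{n+1}}h_n$, the sequence $u_n$ converges in $C^\infty(\mathbb T_N\times\mathbb M_L)$ to a function $u$ with $F(u)=0$. Thus $e^{iEt}u(\varepsilon^3\omega t,y)$ solves (1.1).

Finally, (7.1) and (7.2) give $\|u-u_\varepsilon\|_{C^1}\lesssim M_0^{11-a_0}$. Since $u_\varepsilon$ satisfies (1.4) and $E=\mu+O(L^{-1})$, the theorem is proved. ∎
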